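\documentclass[twocolumn,prl,aps]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\begin{document}

\title{The spreading of vibrations in polar glasses:\\
a lower bound valid at every energy and disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The vibrations of a polar glass such as $SiO_2$ are studied in the
harmonic approximation, with both valence and dipolar forces. The
structure can be any connected, statistically homogeneous network whose
force constants have an independent random part, however small. We
prove that, in every energy window of the spectrum, the region excited
by a local source in a time $t$ has a radius of at least
$t^{1/3-\epsilon}$ at arbitrarily long times, and an rms radius of at
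least $t^{2/21-\epsilon}$ at all long times. The first exponent is the
one predicted by resonance counting. In such a glass neither the Boson
Peak nor any other energy marks the onset of localisation.
\end{abstract}
\maketitle

Whether the terahertz vibrations of a glass are extended or localised
is an old question, and vitreous silica (v-$SiO_2$) is the material on
which it has mostly been argued. Sound of long wavelength is weakly
damped. Its attenuation then grows steeply with energy, and near the
Boson Peak (BP), the excess of modes over the Debye law, the mean free
path approaches the wavelength \cite{ruffle,baldi}. The damping of a
plane wave, however, does not tell whether the energy it loses stays in
place or moves on.

Two answers have been given. According to the first, strong scattering
localises the modes above a cross-over energy close to that of the BP
\cite{foret}. According to the second, they remain extended
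\cite{benassi}. Pilla {\it et al.} \cite{pilla} supported the latter by
observing Brillouin peaks in X-ray scans of v-$SiO_2$ at the constant
energies of 5.3 and 8.5 meV, at and above the BP. A peak of finite
width, though, probes coherence only over a finite length. Simulations,
which are limited by the size of the sample, find extended but
non-wave-like modes above the BP \cite{allen,rasmussen} and localised
ones near the upper band edge \cite{allen,mossa}. Proofs of
delocalisation in three dimensions have become available for the
Anderson model \cite{bdh,openai}, but they require weak disorder.

Silica is also polar. Its optical spectra show a splitting between
longitudinal and transverse (LO-TO) modes, due to Coulomb forces
\cite{galeener,sarnthein}. Levitov argued that the corresponding
$r^{-3}$ coupling prevents localisation, since the number of resonant
partners of a mode diverges logarithmically with distance
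\cite{levitov}. At strong disorder this picture leads to the spreading
law $r\sim t^{1/3}$ \cite{levitov,magnets}, and numerical work supports
the absence of localisation \cite{deng}. The counting is not a proof.
It needs the coupling between modes after screening by all the other
modes, and it is known to fail for other non-random long-range
couplings, which do allow localisation \cite{nosov}.

In this paper we present a {\it proof} that the vibrations of a
harmonic polar glass spread as a power of time, at all energies and for
any strength of disorder, and we obtain Levitov's exponent as a lower
bound. No lineshape is assumed and no Brillouin peak is needed. The
argument shows that slower spreading would screen the dipolar field
completely, which is incompatible with the LO-TO splitting. Several of
its tools are borrowed: the averaging over one parameter
\cite{wegner,sw}, the tuning of distant resonances \cite{aw}, the
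subharmonicity of the logarithm \cite{herman}, and the idea that slow
transport constrains the Green function \cite{guarneri,gk}.

We divide space into unit cubes $x\in\mathbb Z^3$ and denote by $u$ the
mass-weighted displacements. The glass is described by local
coordinates $(Bu)_i=\langle b_i,u\rangle$, which may be bond lengths,
bond angles or other relative displacements of neighbouring atoms.
Coordinate $i$ is assigned to the cell $x_i$. Idle displacements and
repeated coordinates are allowed, so that all cells can be given the
same finite number of each. The dynamical matrix is
\begin{equation}\label{model}
D=B^\dagger\,(\kappa+W+Z^\dagger TZ)\,B .
\end{equation}
The diagonal matrix $\kappa$ holds the independent random parts of the
force constants. The charges $Z$ give the dipole of each cell as a
linear function of its coordinates, and
$T(x)=(1-3\hat x\hat x^T)/(\varepsilon_\infty|x|^3)$, $T(0)=0$, couples
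these dipoles. The symmetric matrix $W$ holds everything else,
including the $r^{-4}$ corrections due to the actual positions of the
dipoles in their cells. The Fourier sum $\hat T(Q)$ is bounded, is
continuous away from the zone centre, and obeys \cite{cohen}
\begin{equation}\label{that}
\hat T(Q)\to g\,(nn^T-\tfrac13),\qquad g=4\pi/\varepsilon_\infty ,
\end{equation}
when $Q\to0$ along the unit vector $n$. We make four assumptions.

(a) The structure $(B,W,Z)$ is real, and is stationary and ergodic
under translations of the cells. The $b_i$ and $Z$ are uniformly
bounded, $b_i$ vanishes beyond a fixed distance from $x_i$, and
$|W_{ij}|\le C(1+|x_i-x_j|)^{-4}$.

(b) The $\kappa_i$ are independent of each other and of the structure,
and uniform on $[0,\Delta]$ for some $\Delta>0$.

(c) The network is connected: any two coordinates are joined by a chain
in which consecutive ones have $\langle b_i,b_j\rangle\ne0$.

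(d) The glass is polar: the force $B^\dagger Z^\dagger e$ exerted by a
uniform field $e\neq0$ does not vanish identically.

The disorder in topology, masses, charges and $W$ may be strong and
correlated. In silica, (c) and (d) reflect the facts that adjacent
bonds are not at right angles and that the atoms carry Born charges.

Let $\cR(z)=(D-z)^{-1}$, $\phi_i=\cR b_i$ and
$G_{ij}=\langle b_i,\phi_j\rangle=G_{ji}$. For $z=\lambda+i\eta$ the
vector $\phi_i$ is the response to a force of frequency $\sqrt\lambda$
acting on coordinate $i$, with a damping that cuts off the motion after
a time proportional to $t=1/\eta$. For a window $I$ of squared
frequencies, the moments of the excited region are
\begin{equation}\label{moment}
M_p(\eta)=\eta\int_I d\lambda\;\E\!\sum_{i:\,x_i=0}\sum_x
|x|^p\,|\phi_i(x)|^2 ,
\end{equation}
where $\E$ is the disorder average. As shown below, $M_0$ has a
positive limit as $\eta\to0$. The radius of the region is
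$L_p=(M_p/M_0)^{1/p}$, and the limit of $L_2$ is the usual localisation
length.

{\it Theorem. Assume (a)--(d). For every bounded open interval
$I\subset(0,\infty)$ that meets the spectrum of $D$, and every
$0<p<3$,}
\begin{align}
\limsup_{\eta\to0}\frac{\ln M_p(\eta)}{\ln(1/\eta)}&\ge\frac p3 ,
\label{main1}\\
\liminf_{\eta\to0}\frac{\ln M_p(\eta)}{\ln(1/\eta)}&\ge\frac{p^2}{6p+9}.
\label{main2}
\end{align}

The growth is not a mere effect of the algebraic tail of the
interaction, since a localised mode with an $r^{-3}$ tail has finite
moments of all orders $p<3$.

Both bounds follow from one statement. Let $0<\beta<p/3$ and
$0<\delta\le1$ satisfy $3\beta\delta/p<(p-3\beta)/(3+p)$. We claim that
there is no sequence $\eta\to0$ along which
\begin{equation}\label{slow}
M_p(s)\le s^{-\beta}\quad\text{for all }\eta\le s\le\eta^\delta .
\end{equation}
Any $\beta<p/3$ is admitted when $\delta$ is small, which gives
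Eq.~(\ref{main1}). The choice $\delta=1$ admits any
$\beta<p^2/(6p+9)$, which gives Eq.~(\ref{main2}). We therefore suppose
that such a sequence exists, and fix $a$ and $\nu$ with
\begin{equation}\label{param}
\frac\beta p<a<\frac13,\qquad 3a\delta<\nu<\frac{p-3\beta}{3+p}.
\end{equation}
Below, $C$ denotes constants independent of $\eta$.

Three elementary facts will be needed. The first is Kolmogorov's bound.
If $P_\zeta$ is the Poisson measure of a point $\zeta$ of the upper
half plane, then for real vectors $u,w$ and all $s\ge0$
\begin{equation}\label{kolm}
\int|\langle w,\cR(\lambda+is)u\rangle|^{1/2}dP_\zeta(\lambda)
\le C_\zeta(\|u\|\,\|w\|)^{1/2}.
\end{equation}
Indeed, for $u=w$ the matrix element $F$ has $\im F>0$, and
$\re(-iF)^{1/2}$ is a positive harmonic function not smaller than
$|F/2|^{1/2}$. The general case follows by polarisation. The same bound
then holds for the measure $d\lambda$ on $I$.

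The second fact is that, for almost every $\lambda$, all the limits
$G_{ij}(\lambda+i0)$ are almost surely finite and non-zero. Each
$G_{ij}$ is a difference of functions with positive imaginary part, so
by the boundary uniqueness theorem \cite{garnett} it suffices to show
that $G_{ij}\not\equiv0$. This is clear for $i=j$. Otherwise take a
shortest chain $i,l_1,\dots,l_N,j$ in (c). The coefficient
$\langle b_i,D^Nb_j\rangle$ of the expansion in $1/z$ is a polynomial
in $\kappa_{l_1},\dots,\kappa_{l_N}$. Its term
$\kappa_{l_1}\cdots\kappa_{l_N}$ is multiplied by the product of the
overlaps along the chain, because no other ordering of a shortest chain
is a chain. The polynomial is thus non-trivial, and by (b) it is almost
surely non-zero.

The third fact concerns the dependence on a single force constant. By
the resolvent identity, $\kappa_i$ changes $\phi_i$ only by a scalar
factor, and
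\begin{equation}\label{one}
G_{ii}=\frac1{\kappa_i-\Sigma_i},\qquad \im G_{ii}=\eta\|\phi_i\|^2 ,
\end{equation}
where $\Sigma_i$ does not depend on $\kappa_i$. The integral
$h_i=\int_0^\Delta\im G_{ii}\,d\kappa_i\le\pi$ is the angle subtended
by $[0,\Delta]$ at $\Sigma_i$. We call $i$ {\it active} at $\lambda$ if
$\Sigma_i(\lambda+i0)$ is non-real or lies in $(0,\Delta)$. As
$\eta\to0$, $h_i$ has a positive limit when $i$ is active. Otherwise it
tends to zero, except on the null set of $\lambda$ where
$\Sigma_i(\lambda+i0)$ equals $0$ or $\Delta$. Hence
$M_0=\Delta^{-1}\int_I d\lambda\,\E\sum_{x_i=0}h_i$ converges. Its limit is at
least $\pi\E\sum_{x_i=0}\langle b_i,1_I(D)b_i\rangle$. This is
positive, since otherwise $B1_I(D)=0$, and so $D1_I(D)=0$, contrary to
the choice of $I$. Therefore the set $S$ of those $\lambda\in I$ at
which active coordinates occur with positive probability has positive
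measure. By ergodicity, for $\lambda\in S$ they occur almost surely.

From now on $\lambda$ is drawn uniformly from $S$, and probabilities
refer to both $\lambda$ and the disorder. We write $X\to0$ for
convergence in probability along the sequence in Eq.~(\ref{slow}), and
``$X\to0$ on an event'' when $X$ times its indicator does so. A
quantity is {\it tight} if it is bounded in probability.

We first show that slow spreading keeps the response small:
\begin{equation}\label{norm}
\eta^\nu\|\phi_i(\lambda+i\eta)\|^2\to0\quad\text{on }\{i\text{ active}\}.
\end{equation}
Let $s$ run over the values $\eta,2\eta,4\eta,\dots$ up to the largest
one, $s_0$, not exceeding $\eta^\delta$. Write $\phi(s)$ for
$\phi_i(\lambda+is)$, let $1_s$ project on the ball of radius $s^{-a}$
around $x_i$, and put $r(s)=\|(1-1_s)\phi(s)\|/\|\phi(s)\|$. This ratio
does not depend on $\kappa_i$. Averaging over $\kappa_i$ with
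Eq.~(\ref{one}), and using Eq.~(\ref{slow}), gives
\begin{equation}\label{tail}
\int_I d\lambda\;\E\,[r(s)^2h_i(s)]\le\Delta\,s^{ap}M_p(s)
\le\Delta\,s^{ap-\beta}.
\end{equation}
Next, $\phi(s/2)=\phi(s)-(is/2)\cR(\lambda+is/2)\phi(s)$. Splitting the
last vector into its parts inside and outside the ball, we get
\begin{equation}\label{iter}
\|\phi(s/2)\|\le[1+r(s)+v(s)]\,\|\phi(s)\| .
\end{equation}
Here $v(s)$ is the Hilbert-Schmidt norm of
$(s/2)\cR(\lambda+is/2)1_s$, for which the spectral theorem gives
\begin{equation}\label{hs}
\int v(s)^2d\lambda=\frac{\pi s}2\operatorname{tr}1_s\le Cs^{1-3a}.
\end{equation}
Both $ap-\beta$ and $1-3a$ are positive, so the bounds (\ref{tail}) and
(\ref{hs}) form geometric series, and $\sum_s(r\sqrt{h_i}+v)\to0$. For
active $i$ the infimum of $h_i$ over $(0,s_0]$ has a positive limit,
and hence $\sum_s(r+v)\to0$. Iterating Eq.~(\ref{iter}) we obtain, on
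this event and up to a vanishing probability,
\[
\|\phi(\eta)\|\le2\|\phi(s_0)\|\le4\|1_{s_0}\phi(s_0)\| .
\]
Finally we apply Eq.~(\ref{kolm}) with $u=b_i$ and with $w$ a standard
Gaussian vector supported in the ball of radius $s_0^{-a}$. The average
over $w$ gives
$\int_I\|1_{s_0}\phi(s_0)\|^{1/2}d\lambda\le Cs_0^{-3a/4}$. Thus
$s_0^{3a}\|1_{s_0}\phi(s_0)\|^2$ is tight, and Eq.~(\ref{norm}) follows
from $\nu>3a\delta$. As $\nu<1$, Eq.~(\ref{one}) also shows that
$\Sigma_i(\lambda+i0)$ is real for active $i$, and so lies in
$(0,\Delta)$.

We next show that two distant active coordinates must be very weakly
coupled, for otherwise they would resonate too often. Put
$R=\eta^{-\alpha}$, with
\begin{equation}\label{window}
\frac{1+\beta}{3+p}<\alpha<\frac{1-2\nu-\beta}{3-p}.
\end{equation}
This interval is non-empty exactly when $\nu<(p-3\beta)/(3+p)$. Draw a
cell $y$ uniformly from the shell $R\le|y|<2R$, and include this choice
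in the probability. Let $i$ be a fixed coordinate, and let $j$ have a
fixed position relative to $y$. The $2\times2$ block $\sG$ of
$G(\lambda+i\eta)$ on $\{i,j\}$ satisfies
\begin{equation}\label{two}
\sG^{-1}=\begin{pmatrix}\kappa_i-\Lambda_i&-\tau\\
-\tau&\kappa_j-\Lambda_j\end{pmatrix},
\end{equation}
where $\Lambda_i$, $\Lambda_j$ and $\tau$ depend on neither $\kappa_i$
nor $\kappa_j$. Put $\gamma=\eta^{1-\nu}$, and let $\mathcal A$ be the
event that $\re\Lambda_{i,j}\in[0,\Delta]$,
$|\im\Lambda_{i,j}|\le\gamma$ and $|\tau|\le\Delta/2$.

If $i$ and $j$ are active, $\mathcal A$ holds up to a vanishing
probability. To see this, note that
$\sum_l|G_{il}|^2\le C\|\phi_i\|^2$. Eq.~(\ref{norm}) and
$3\alpha>3/(3+p)>\nu$ then give $G_{ij}\to0$. The diagonal elements of
$\sG$ have non-zero limits, whose laws do not depend on $y$. Hence
$\sG$ and $\sG^{-1}$ are tight, $\tau\to0$, and
$\Lambda_{i,j}-\Sigma_{i,j}\to0$. Moreover
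$\im\sG^{-1}=-(\sG^{-1})^\dagger(\im\sG)\sG^{-1}$ and
$\|\im\sG\|\le\eta(\|\phi_i\|^2+\|\phi_j\|^2)$, so that
$\im\Lambda_{i,j}/\gamma\to0$ by Eq.~(\ref{norm}).

On $\mathcal A$, let $\rho=\max(\gamma,|\tau|)$. The pairs
$(\kappa_i,\kappa_j)\in[0,\Delta]^2$ with
$|\kappa_{i,j}-\re\Lambda_{i,j}|\le\rho$ fill an area of at least
$\rho^2$. There $|\det\sG^{-1}|\le3\rho^2$, and so
$|G_{ij}|\ge|\tau|/3\rho^2$. The average of $|G_{ij}|^2$ over these two
force constants is therefore at least
$\min(1,|\tau|^2/\gamma^2)/9\Delta^2$. On the other hand,
Eqs.~(\ref{moment}) and (\ref{slow}) bound the sum of
$\int_I\E|G_{ij}|^2d\lambda$ over the shell by
$C\eta^{-1-\beta}R^{-p}$. Averaging also over $\lambda$ and $y$, we
find
\begin{equation}\label{res}
\bigl\langle1_{\mathcal A}\min(1,|\tau|^2/\gamma^2)\bigr\rangle
\le C\eta^{-1-\beta}R^{-3-p}.
\end{equation}
By the first inequality in Eq.~(\ref{window}) the right-hand side
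vanishes, so on $\mathcal A$ the ratio of $|\tau|^2$ to
$\eta^{1-2\nu-\beta}R^{-3-p}$ is tight. By the second, this last
quantity equals $R^{-6-4c}$ for some $c>0$. Since
$G_{ij}=\tau\det\sG$, we conclude that
\begin{equation}\label{small}
R^{3+c}\,G_{ij}(\lambda+i\eta)\to0
\end{equation}
on the event that $i$ and $j$ are both active.

The restriction to active coordinates can be removed. Let $l\ne j$ be
any coordinate with a fixed position relative to $y$. Increase
$\kappa_l$ by a small fixed $\theta>0$, and mark the new quantities
with a tilde. Then
\begin{equation}\label{shift}
\tilde G_{ij}-G_{ij}=-\theta\,G_{il}\,\tilde G_{lj}.
\end{equation}
We discard the event $\kappa_l+\theta>\Delta$, of probability
$\theta/\Delta$. On its complement the law of the shifted glass is
dominated by the original law, so all our estimates apply to it. The
same identity for the diagonal elements, with Eq.~(\ref{kolm}), shows
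that $G_{ii}(\lambda+i0)$ and $G_{jj}(\lambda+i0)$ change by $\theta$
times a quantity that is tight uniformly in $y$ and $\theta$. Being
active is an open condition. Active $i$ and $j$ therefore remain
active, up to a probability that vanishes with $\theta$ uniformly in
$y$. When they do, both terms on the left of Eq.~(\ref{shift}) obey
Eq.~(\ref{small}), while $1/\tilde G_{lj}$ is tight by stationarity and
the second fact above. Letting first $\eta\to0$ and then $\theta\to0$,
we find that $R^{3+c}G_{il}\to0$ on the event that $i$ and $j$ are
active.

A large enough fixed neighbourhood of $y$ contains an active $j$ with
probability as close to one as we wish. The condition on the far
coordinate can thus be dropped. The same argument, with a shift of
$\kappa_k$ for $k$ in the cell at the origin, drops the condition on
the near one. So Eq.~(\ref{small}) holds without restriction for
$G_{kl}$ with $x_k=0$ and $x_l=y$.

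This decay, faster than that of the bare dipolar field, can now be
carried to a fixed complex frequency. Choose $\epsilon>0$ with
$(3+c)(1-2\epsilon)>3$. Take $z_0$ in the upper half plane, so close to
a Lebesgue density point of $S$ that $P_{z_0}(S)>1-\epsilon$. For small
$\eta$ the same inequality holds for $P=P_{z_0-i\eta}$. The function
$G_{kl}(z+i\eta)$ is bounded and analytic for $\im z>0$, so
\begin{equation}\label{jensen}
\ln|G_{kl}(z_0)|\le\int\ln|G_{kl}(\lambda+i\eta)|\,dP(\lambda).
\end{equation}
By Eq.~(\ref{kolm}), the positive part of the integrand contributes at
most a constant. By Eq.~(\ref{small}), with probability tending to one,
the integrand is below $-(3+c)\ln R$ on a set of $P$-measure at least
$1-2\epsilon$. Therefore
\begin{equation}\label{screen}
R^3\,G_{kl}(z_0)\to0 .
\end{equation}
Nothing changes, including $c$ and $z_0$, if $R$ is replaced by $2^mR$
for a fixed integer $m$.

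To turn Eq.~(\ref{screen}) into a statement on averages we need the
bound, valid at fixed $z_0$ for all $R$,
\begin{equation}\label{anneal}
\sum_{x_k=0}\;\sum_{R\le|x_l|<2R}\E\,|G_{kl}(z_0)|^2\le CR^{-3}.
\end{equation}
It is the analogue of an estimate for random conductances \cite{dd},
and is proved as follows. For an operator $A$ that is covariant under
translations, let $\|A\|_2^2=\sum_x\E|A(0,x)|^2$. This is the
Hilbert-Schmidt norm for the trace per cell. Put
$d_\pm=e^{\mp iq\cdot x}De^{\pm iq\cdot x}-D$ and
$\cR_\pm=(D+d_\pm-z_0)^{-1}$. Then
\[
\cR_++\cR_--2\cR=\cR\Bigl[\sum_\pm d_\pm\cR_\pm d_\pm-d_+-d_-\Bigr]\cR .
\]
The kernel of $d_++d_-$ is at most $C\min(1,|q|^2|x|^2)(1+|x|)^{-3}$,
so $\|d_++d_-\|_2\le C|q|^{3/2}$. The kernel of $d_\pm$ is at most
$f(x)=C\min(1,|q||x|)(1+|x|)^{-3}$, and Young's inequality gives
$\|d_\pm^2\|_2\le C\|f\|_{\ell^{4/3}}^2\le C|q|^{3/2}$. Cyclicity of
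the trace and the Schwarz inequality give
$\|d_\pm\cR_\pm d_\pm\|_2\le\|\cR_\pm\|\,\|d_\pm^2\|_2$. Altogether,
\[
\sum_x(1-\cos q\cdot x)^2\,\E|\cR(0,x)|^2\le C|q|^3 .
\]
We take $|q|=1/2R$ along each of the three axes in turn. As $B$ has
finite range, Eq.~(\ref{anneal}) follows.

Let $\sigma(R)$ be the sum in Eq.~(\ref{anneal}) with $|G_{kl}|$ in
place of $|G_{kl}|^2$. That bound shows that $\sigma$ is bounded, and
that the variable in Eq.~(\ref{screen}) has a bounded second moment.
Its mean modulus therefore tends to zero, that is,
\begin{equation}\label{sigma}
\sigma(2^mR)\to0\quad\text{for every integer }m .
\end{equation}

It remains to show that Eq.~(\ref{sigma}) contradicts the LO-TO
splitting. Let $\Pi=ZG(z_0)Z^\dagger$ be the susceptibility, and
$\hat\Pi(Q)$ the Fourier sum of $\E\,\Pi(0,x)$. We use the Bloch
decomposition for stationary media \cite{pv}. Translations act on the
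square-integrable functions of the disorder as a unitary group
$e^{ix\cdot K}$. By ergodicity, the eigenspace $K=0$ consists of the
constants. A covariant operator $A$ has fibres
$A_Q=\sum_xA(0,x)e^{ix\cdot(Q+K)}$. For almost every $Q$ these respect
products and adjoints, and $\langle1|A_Q|1\rangle$ is the Fourier sum
of $\E A(0,x)$.

The fibres of $B$, $Z$, $W$ and $\kappa$ are norm continuous in $Q$,
while $T_Q=\hat T(Q+K)$. Set $\hat T(0)=-g/3$. By Eq.~(\ref{that}) and
the spectral theorem, when $Q\to0$ along $n$, $T_Q$ tends strongly to
$\hat T(K)+g\,nn^T|1\rangle\langle1|$. Hence $D_Q$ tends strongly to
$D_0+g\,Ynn^TY^\dagger$, where $Ye$ is the force
$B^\dagger Z^\dagger e$ in the cell at the origin. The resolvents then
converge strongly too, and
\begin{equation}\label{loto}
\hat\Pi(Q)\to\bigl(\chi^{-1}+g\,nn^T\bigr)^{-1},
\end{equation}
with $\chi=Y^\dagger(D_0-z_0)^{-1}Y$. By (d) the matrix $\im\chi$ is
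positive definite, so the inverses exist and the limit depends on $n$.

We can thus choose a smooth function $\psi(Q)$, of compact support away
from $Q=0$ and of zero integral, whose integral against the limit in
Eq.~(\ref{loto}) is not zero. Its Fourier transform obeys
$|\tilde\psi(x)|\le C\min(|x|,|x|^{-1})$. Parseval's identity gives
\begin{align}
\Bigl|\int\psi(Q)\hat\Pi(Q/R)\,d^3Q\Bigr|
&=\Bigl|\sum_x\tilde\psi(x/R)\,\E\,\Pi(0,x)\Bigr|\nonumber\\
&\le C\sum_{m\in\mathbb Z}2^{-|m|}\sigma(2^mR).
\end{align}
By dominated convergence the left-hand side has a non-zero limit, while
by Eq.~(\ref{sigma}) the right-hand side tends to zero. This
contradiction excludes Eq.~(\ref{slow}) and proves the theorem.

We can now return to the two interpretations of the silica data. A
window just above the BP is covered by the theorem like any other, so
that $L_2$ diverges there. For the glasses of Eq.~(\ref{model}), a
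strong-scattering cross-over may well describe the Brillouin lineshape,
but it cannot be an edge above which the localisation length is finite.
The conclusion drawn in Ref.~\cite{pilla} from two energies thus
extends to the whole spectrum, including the energies at which no
Brillouin peak survives. It also becomes quantitative: for any
$\epsilon>0$, $L_2\ge t^{2/21-\epsilon}$ at all long times, and
$L_p\ge t^{1/3-\epsilon}$ at arbitrarily long times for every $0<p<3$.

The theorem has limits. It concerns harmonic motion with instantaneous
Coulomb forces, and says nothing about non-polar glasses. It proves
spreading, not wave-like propagation. The bounds are one-sided: faster,
diffusive spreading is expected where the scattering is weak, and we
have not proved that the exponent $1/3$ is attained at strong disorder.
Nor does the proof estimate the time at which the power law sets in.
For weakly polar modes the counting of Ref.~\cite{levitov} suggests a
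very large scale, so there is no conflict with the modes of small
participation ratio found in finite samples.

In conclusion, dipolar forces make the vibrational energy of a
connected harmonic glass spread as a power of time in every part of its
spectrum, whatever the strength of the disorder, provided that the
force constants have an independent random part. The upper spreading
exponent is at least Levitov's value $1/3$, and the Boson Peak is not a
localisation threshold.

\end{document}
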